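\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Vv}{\mathcal V}
\newcommand{\Ee}{\mathcal E}
\newcommand{\wT}{\widetilde T}
\newcommand{\wS}{\widetilde S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{prop}[theo]{\sc Proposition}
\newtheorem{lemm}[theo]{\sc Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{\sc Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Simultaneous dense and nondense orbits on tori]{Simultaneous dense and nondense orbits on tori:\\ the exact obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

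\begin{abstract}
Let $T$ and $S$ be ergodic endomorphisms of the $d$-torus. We show that, unless they have a common power, the points that equidistribute under $S$ and have nondense orbit under $T$ form a set of full Hausdorff dimension in every open set. No commutativity, hyperbolicity, irreducibility or transversality is assumed. For two arbitrary $C^2$-Anosov diffeomorphisms of the $2$-torus, we show that either they have the same points with dense orbit or the mixed set has dimension two, and we determine which case occurs. The main tool is a random perturbation of Haar measure whose bias cannot be seen from finitely many prescribed factors.
\end{abstract}
\maketitle

\section{Introduction}

For a continuous map $f$ of $\TT^d$, let $D(f)$ be the set of points whose forward orbit is dense, and let $ND(f)$ be its complement. An endomorphism $S$ of $\TT^d$ is an integer matrix. It is ergodic for the Haar measure $m$ exactly when no eigenvalue is zero or a root of unity. In that case the set $Eq(S)\subset D(S)$ of points whose forward orbit equidistributes has full measure. The set $ND(S)$ is null, but it is \emph{thick}: it has Hausdorff dimension $d$ in every nonempty open set \cite{BFK}. Neither fact says anything about the mixed set $ND(T)\cap D(S)$ of two maps.

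Bergelson, Einsiedler and Tseng \cite{BET} proved that the mixed set has full dimension for commuting automorphisms without rank-one factors, when $T$ is hyperbolic. Tseng \cite{Ts} proved that it is dense and uncountable for hyperbolic automorphisms, and for $C^2$-Anosov diffeomorphisms, of $\TT^2$ whose stable foliations are everywhere transverse. Lytle and Maier \cite{LM} obtained $\dim(ND(T)\cap Eq(S))=d$ for hyperbolic endomorphisms whose stable subspaces span $\RR^d$, with a variant for ergodic automorphisms. Einsiedler and Maier \cite{EM} obtained it for totally irreducible automorphisms with different weak stable subspaces. They conjectured that the set is dense unless there are strong coincidences between $S$ and $T$, and they left open an explicit pair on $\TT^4$. There is also a Host-type theorem of Hochman for noncommuting pairs, which needs irreducibility, expansion and multiplicatively independent eigenvalues (see \cite[Section~1.4]{Ho}). Here we decide the question for all ergodic pairs.

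\subsection{Statement of results}
Write $T\sim S$ if $T^a=S^b$ for some integers $a,b\ge1$.

\begin{theo}\label{thmMain}
Let $T,S$ be ergodic endomorphisms of $\TT^d$, $d\geq1$. If $T\not\sim S$, then $ND(T)\cap Eq(S)$ is thick. If $T\sim S$, then $ND(T)\cap D(S)$ is empty.
\end{theo}

This proves the conjecture of \cite{EM}. It also shows that $Eq(S)\subset Eq(T)$ forces $T\sim S$. For integer matrices this is Schmidt's conjecture on normality \cite{S1}, which was proved for commuting matrices by Brown and Moran \cite{BM} and for $d=2$ by Brown, Moran and Pollington \cite{BMP}.

Call $T$ \emph{totally irreducible} if all its powers have irreducible characteristic polynomial.

\begin{theo}\label{thmFamily}
Let $T$ be an ergodic endomorphism of $\TT^d$, and let $\Ss$ be any family of ergodic endomorphisms $S\not\sim T$.
\begin{enumerate}
\item[(a)] The set $ND(T)\cap\bigcap_{S\in\Ss}D(S)$ is thick.
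\item[(b)] If $\Ss$ is finite or $T$ is totally irreducible, then $ND(T)\cap\bigcap_{S\in\Ss}Eq(S)$ is thick.
\end{enumerate}
\end{theo}

Some hypothesis is needed in (b); see Remark~\ref{remInfinite}. It was conjectured in \cite[Section~1]{BET} that $ND(T_1)\cap ND(T_2)\cap D(S_1)\cap D(S_2)$ is nonempty, and perhaps of full dimension, for commuting maps in general position. We prove this too. The hypothesis below says that no pair $T_i,S$ has a rank-one factor.

\begin{theo}\label{thmCommuting}
Let $T_1,\dots,T_q$ and the members of a family $\Ss$ be pairwise commuting ergodic endomorphisms of $\TT^d$. Suppose that $T_i^aS^b-I$ is nonsingular for all $i$, all $S\in\Ss$ and all $(a,b)\in\ZZ^2\setminus\{0\}$. Then $\bigcap_i ND(T_i)\cap\bigcap_{S\in\Ss}Eq(S)$ is thick.
\end{theo}

Now let $\wT,\wS$ be $C^2$-Anosov diffeomorphisms of $\TT^2$, and let $Eq(\wS)\subset D(\wS)$ be the set of points whose forward orbit equidistributes for the SRB measure of $\wS$. By the Franks--Manning theorem \cite[Theorem~18.6.1]{KH}, we have $\wT=\phi^{-1}T\phi$ and $\wS=\psi^{-1}S\psi$, where $T,S$ are hyperbolic automorphisms and $\phi,\psi$ are homeomorphisms homotopic to the identity. Let $E_T^-$ and $E_T^+$ denote the stable and unstable subspaces of $T$. Following Furstenberg \cite{Fu}, call a closed $T$-invariant set $\Omega$ \emph{restricted} if $\Omega+K\ne\TT^2$ for every closed set $K=TK\neq\TT^2$.

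\begin{theo}\label{thmAnosov}
For any two $C^2$-Anosov diffeomorphisms $\wT,\wS$ of $\TT^2$, either $D(\wT)=D(\wS)$ or $\dim(ND(\wT)\cap D(\wS))=2$. More precisely:
\begin{enumerate}
\item[(a)] If the two stable directions differ throughout a nonempty open set $O$, then $ND(\wT)\cap Eq(\wS)\cap O$ has dimension $2$. The same holds with $\bigcap_kEq(\wS_k)$ for countably many such $\wS_k$.
\item[(b)] If the stable foliations coincide, there is $v\in\TT^2$ with $\phi(x)-\psi(x)\in v+E_T^-$ for all $x$. If the $\omega$-limit set $\omega_T(v)$ is restricted, then $D(\wT)=D(\wS)$. Otherwise $ND(\wT)\cap D(\wS)$ is thick.
\end{enumerate}
\end{theo}

The hypothesis of \cite{Ts} is the case $O=\TT^2$ of (a). We do not treat nonlinear maps in higher dimensions, nor several noncommuting maps $T_i$ at once.

\subsection{Idea of proof and outline of paper}
We start from a Haar-random point and make smaller and smaller corrections, the $k$th of which keeps $T^{Lk}x$ away from the origin. The law of the limit resembles a Riesz product, a familiar tool for normality (see \cite{BM}). Its large Fourier coefficients occur only at short combinations of characters from one $T$-orbit.

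Such combinations can resonate with $S$. If $T=\operatorname{diag}(2,3)$ and $S=\operatorname{diag}(4,3)$, then each coordinate of a point of $Eq(S)$ equidistributes under $T$, so the corrections must be invisible in both coordinates. We therefore split each correction into random summands, one orthogonal to each resonant subspace, much as in additive secret sharing.

Section~\ref{secMeasure} constructs the measure. Section~\ref{secArithmetic} shows that finitely many proper subspaces account for all resonances. Section~\ref{secProofs} proves the theorems.

\section{Constructing the measure}\label{secMeasure}

Put $e(t)=e^{2\pi it}$ and $\hat\mu(\zeta)=\int e(\zeta\cdot x)\,d\mu(x)$, and let $\|t\|$ be the distance from $t$ to $\ZZ$. The function $s(t)=\int_{-1/2}^{1/2}e(tu)\,du$ vanishes at the nonzero integers and satisfies
\[|s|\le1,\qquad |s'|\le2,\qquad \sum_{l\in\ZZ}s(t-l)^2=1.\]

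A nonsingular matrix is \emph{nondegenerate} if no quotient of two distinct eigenvalues is a root of unity. Every nonsingular matrix has a nondegenerate power. Schmidt \cite{S2} proved that a nonzero linear recurrence of order at most $d$, whose characteristic roots have this property, has fewer than $Z$ zeros, where $Z$ depends only on $d$. Applying this to linear functionals of $B^n\eta$ gives:
\begin{equation}\label{eqSpan}
\text{if $B$ is nondegenerate, then $B^{h_1}\eta,\dots,B^{h_Z}\eta$ span $\QQ[B]\eta$ whenever $h_1<\dots<h_Z$.}
\end{equation}

Fix $\delta=\frac12e^{-8Z}$. Let $\rho(t)=(1-\delta)^{-1}$ if $\|t\|\ge\delta/2$, and $\rho(t)=0$ otherwise. Then $\rho\le2$, and the Fourier coefficients of $\rho$ satisfy $\rho_0=1$ and $|\rho_l|\le\min(2\delta,1/|l|)$ for $l\ne0$.

\subsection{The random point}
Let $r\ge1$ and $R\ge10r/\delta$. An \emph{$R$-scheme} consists of vectors $\xi_k\in\ZZ^d$ and $g_{k,1},\dots,g_{k,r}\in\RR^d$, for $k\ge1$, such that
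\begin{equation}\label{eqScheme}
\xi_k\cdot g_{k,i}=1,\qquad |g_{k,i}|\le R^{-k},\qquad |\xi_j\cdot g_{k,i}|\le R^{j-k}\quad(j<k).
\end{equation}
Let $\tau_k$ be the law of $(u+u')g_{k,1}+\sum_{i=1}^ru_ig_{k,i}$, where $u,u',u_1,\dots,u_r$ are independent and uniform on $[-\frac12,\frac12]$. Under $\tau_k$, the number $\xi_k\cdot z$ is uniform modulo one. Hence $\rho(\xi_k\cdot(x+z))\,d\tau_k(z)$ is a probability measure for every $x\in\TT^d$.

Let $X_0$ have law $\mu_0=m$. Given $X_{k-1}=x$, choose $z_k$ according to this probability measure, and put $X_k=X_{k-1}+z_k$. The law of $X_k$ is
\begin{equation}\label{eqLaw}
\mu_k=\rho(\xi_k\cdot x)\,(\mu_{k-1}*\tau_k)\le 2^km.
\end{equation}
Since $|z_k|\le2rR^{-k}$, the limit $X=\lim X_k$ exists, and
\begin{equation}\label{eqTail}
\dist(X,X_k)\le\frac{2r}{R-1}R^{-k}\le R^{-k}\qquad(k\ge0).
\end{equation}
We call the law $\mu$ of $X$ the \emph{measure of the scheme}.

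\begin{lemm}\label{lemmDimension}
For $\mu$-almost every $x$ we have $\|\xi_k\cdot x\|\ge\delta/4$ for all $k$. If $\mu(E)=1$ and $O$ is a ball of radius greater than $2r/(R-1)$, then $\dim(E\cap O)\ge d-\log2/\log R$.
\end{lemm}

\begin{proof}
Almost surely $\|\xi_j\cdot X_j\|\ge\delta/2$, and $\sum_{k>j}|\xi_j\cdot z_k|\le2r/(R-1)\le\delta/4$. This proves the first claim. By \eqref{eqTail} with $k=0$, we have $\mu(O)>0$. If $R^{-k}\le t<R^{1-k}$, then \eqref{eqLaw} and \eqref{eqTail} give
\[\mu(B(x,t))\le\mu_k(B(x,2t))\le2^k(4t)^d\ll t^{\,d-\log2/\log R}.\]
Now apply the mass distribution principle.
\end{proof}

\subsection{Large Fourier coefficients}

\begin{lemm}\label{lemmFourier}
Let $0<\eps<1$ and $|\hat\mu(\zeta)|>\eps$. Then
\[\zeta=\sum_{j=1}^Jl_j\xi_{k_j},\qquad k_1<\dots<k_J,\qquad 0<|l_j|\le\frac1\eps,\qquad J\le\frac{\log(1/\eps)}{8Z},\]
with integers $l_j$ and with the following property. If $a\le b$ and the block $\sum_{j=a}^bl_j\xi_{k_j}$ is orthogonal to $g_{k_b,i}$ for some $i$, then $a>1$ and $R^{k_a-k_{a-1}}\le4\eps^{-2}$.
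\end{lemm}

\begin{proof}
Expand $\rho$ in \eqref{eqLaw}. This is legitimate because $\mu_{k-1}*\tau_k$ has bounded density. Writing $\zeta_l=\zeta-l\xi_k$, we obtain
\[\hat\mu_k(\zeta)=\sum_{l\in\ZZ}s(\zeta\cdot g_{k,1}-l)^2\,\rho_l\,\hat\mu_{k-1}(\zeta_l)\prod_{i=1}^rs(\zeta_l\cdot g_{k,i}).\]
The weights $s(\zeta\cdot g_{k,1}-l)^2$ sum to one, so
\[|\hat\mu_k(\zeta)|\le\sup_l\Big|\rho_l\,\hat\mu_{k-1}(\zeta_l)\prod_is(\zeta_l\cdot g_{k,i})\Big|.\]
Choose $k$ with $|\hat\mu_k(\zeta)|>\eps$, and iterate this inequality down to $\hat\mu_0$, which vanishes away from $0$. Discard the steps with $l=0$, whose factors are at most one. We obtain $\zeta=\sum_{j=1}^J l_j\xi_{k_j}$ with
\[\prod_{b=1}^J\Big(|\rho_{l_b}|\prod_{i=1}^r\Big|s\Big(g_{k_b,i}\cdot\sum_{j<b}l_j\xi_{k_j}\Big)\Big|\Big)>\eps.\]
All factors are at most one, and the bounds on $l_j$ and $J$ follow from those on $\rho_l$.

If the block is orthogonal to $g_{k_b,i}$, then the corresponding argument of $s$ equals $t-l_b$, where $t=g_{k_b,i}\cdot\sum_{j<a}l_j\xi_{k_j}$. Thus $\eps<|s(t-l_b)|\le2|t|$, which forces $a>1$. Finally $|t|\le2\eps^{-1}R^{k_{a-1}-k_a}$ by \eqref{eqScheme}.
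\end{proof}

The next lemma is a form of the Davenport--Erd\H os--LeVeque criterion \cite{DEL}.

\begin{lemm}\label{lemmCriterion}
Let $S$ be an ergodic endomorphism with transpose $B$, and write $Q=\log N$. Suppose that, for all large $N$ and all $\eta\in\ZZ^d$ with $0<|\eta|\le e^{Q^3}$, the set
\[\Nn(\eta)=\{1\le n\le N:|\hat\mu(B^n\eta)|>Q^{-2}\}\]
has at most $N/Q^2$ elements. Then $\mu(Eq(S))=1$.
\end{lemm}

\begin{proof}
Fix $\eta\ne0$. Put $F_N(x)=\frac1N\sum_{n\le N}e(B^n\eta\cdot x)$ and $H=\lfloor Q^2\rfloor$. Averaging over $H$ shifts of $n$ changes $F_N$ by $O(H/N)$. By Cauchy--Schwarz,
\[\int|F_N|^2d\mu\ll\frac{H^2}{N^2}+\frac1{H^2}\sum_{0\le h,h'<H}\frac1N\sum_{n\le N}\big|\hat\mu\big(B^n(B^h-B^{h'})\eta\big)\big|\ll Q^{-2},\]
because $0<|(B^h-B^{h'})\eta|\le e^{Q^3}$ when $h\ne h'$ and $N$ is large. This bound is summable along $N_j=\lfloor\exp(j^{2/3})\rfloor$, so $F_{N_j}\to0$ almost everywhere. Since $N_{j+1}/N_j\to1$, also $F_N\to0$ almost everywhere. Weyl's criterion finishes the proof.
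\end{proof}

\section{The arithmetic of the measure for $T$}\label{secArithmetic}

In this section $T\not\sim S$ are ergodic and nondegenerate, with transposes $A$ and $B$. For $p\ge1$, the map $t\mapsto t^p$ is injective with nonzero derivative on the spectrum of $A$. Hence $A$ is a polynomial in $A^p$, and every $A^p$-invariant subspace is $A$-invariant.

\subsection{Resonant subspaces}
Let $\pi_\theta$ and $\varpi_\lambda$ be the spectral projections of $\CC^d$ onto the generalized eigenspaces of $A$ and $B$, respectively. Put $\pi^+=\sum_{|\theta|>1}\pi_\theta$. The spectral radii of $A$ and $B$ exceed one by Kronecker's theorem, so we may define $b_0>0$ by $\operatorname{rad}(B)=\operatorname{rad}(A)^{b_0}$.

Say that a pair of eigenvalues $(\theta,\lambda)$ has \emph{slope} $b\in\QQ$ if $\lambda^h=\theta^p$ for some integers $p$ and $h\geq1$ with $p/h=b$. Since $\theta$ is not a root of unity, a pair has at most one slope. For rational $b>0$, put
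\[\Pi_b=\sum_{(\theta,\lambda)\text{ of slope }b}\pi_\theta\varpi_\lambda,\]
and let $V_b$ be the largest $A$-invariant subspace of $\QQ^d$ contained in the image of $\Pi_b$. Let $V_*$ be the sum of all subspaces of $\QQ^d$ that are invariant under $A$ and $B$ and on which $A^p=B^h$ for some positive integers with $p/h=b_0$. Define
\[\Vv(T,S)=\{V_b:b\neq b_0\}\cup\{V_*\}.\]

\begin{lemm}\label{lemmResonant}
The family $\Vv(T,S)$ consists of at most $d^2+2$ proper $A$-invariant subspaces, one of which is $\{0\}$.
\end{lemm}

\begin{proof}
At most $d^2$ of the maps $\Pi_b$ are nonzero. If $\Pi_b$ is invertible, then every $\theta$ and every $\lambda$ occurs in a pair of slope $b$, and therefore $b=b_0$. The space $V_*$ is a sum of finitely many of the subspaces in its definition, so $A$ and $B$ have a common power on it. It is proper because $T\not\sim S$.
\end{proof}

The next lemma rests on the Liouville-type estimate of Katznelson \cite{Ka}.

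\begin{lemm}\label{lemmTop}
Let $V\subsetneq\QQ^d$ be $A$-invariant. There is a constant $C$ with the following property. Let $Y\ge1$, and let $u_0,u_1,\ldots\in\ZZ^d$ be finitely many vectors with $\sum|u_c|\le e^Y$ and $u_0\notin V$. Let $\kappa_c\ge0$ be integers with $\kappa_0\ge\kappa_c+CY$ for all $c\ge1$. Then $y=\sum A^{\kappa_c}u_c\notin V$. If $V=\{0\}$, then moreover $|\pi^+y|\ge e^{-CY}$.
\end{lemm}

\begin{proof}
Passing to $\ZZ^d/(V\cap\ZZ^d)$, we may assume $V=\{0\}$. By Kronecker's theorem, $A$ has an eigenvalue of modulus greater than one on $\QQ[A]u_0$, so $\pi^+u_0\ne0$. The coordinates of $\pi^+u_0$ lie in a fixed number field, have bounded denominators, and have conjugates of size $O(e^Y)$. Taking a norm gives $|\pi^+u_0|\ge e^{-C'Y}$.

Since $A^{-1}$ contracts the image of $\pi^+$ exponentially, for large $C$ we have
\[|A^{-\kappa_0}\pi^+y-\pi^+u_0|\le\tfrac12e^{-C'Y}.\]
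Therefore $|\pi^+y|\gg|A^{-\kappa_0}\pi^+y|\ge\frac12e^{-C'Y}$.
\end{proof}

\subsection{Equidistribution under $S$}

\begin{prop}\label{propKey}
Consider an $R$-scheme with $\xi_k=A^{Lk}\chi$, where $L\ge1$ and $\chi\in\ZZ^d$. Suppose that, for every $k$ and every $V\in\Vv(T,S)$, one of the vectors $g_{k,i}$ is orthogonal to $V$. Then the measure of the scheme satisfies $\mu(Eq(S))=1$.
\end{prop}

\begin{proof}
We check the hypothesis of Lemma~\ref{lemmCriterion}. Suppose that $N$ is large, $0<|\eta|\le e^{Q^3}$ and $\#\Nn(\eta)>N/Q^2$. All estimates below are uniform in $\eta$.

\medskip\noindent\emph{Step 1: two nearby intervals with the same pattern.}
Cover the integers in $[\sqrt N,N]$ by consecutive intervals of $\lfloor Q^3\rfloor$ integers. The intervals with fewer than $Z$ elements of $\Nn(\eta)$ contain $O(N/Q^3)$ such elements in total. So at least $N/(2Q^5)$ intervals contain $Z$ or more.

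Let $n$ be the left endpoint of such an interval, and choose elements $n+h_1<\dots<n+h_Z$ of $\Nn(\eta)$ in it. Apply Lemma~\ref{lemmFourier} with $\eps=Q^{-2}$ to each $B^{n+h_t}\eta$, and list all the exponents of $A$ that occur as $a_1<\dots<a_P$. Then
\begin{equation}\label{eqRep}
B^{n+h_t}\eta=\sum_{j=1}^Pl_{tj}A^{a_j}\chi\quad(1\le t\le Z),\qquad|l_{tj}|\le Q^2,\qquad P\le\tfrac14\log Q,
\end{equation}
and for each $j$ some $l_{tj}$ is nonzero. There are $\exp(O((\log Q)^2))$ possibilities for $P$, $(h_t)$ and $(l_{tj})$. Put $G=\exp((\log Q)^3)$. Then these data agree on a set $\Ee$ of at least $N/G$ left endpoints.

We now \emph{freeze} some of the gaps $a_{j+1}-a_j$, shrinking $\Ee$ and increasing $G$ as we go. We maintain two properties: $\#\Ee\ge N/G$, and each frozen gap has a single value, at most $G$, for all $n\in\Ee$. Initially no gap is frozen. Suppose that at least half of the $n\in\Ee$ have an unfrozen gap of size at most $G^2$. Then at least $N/(2PG^3)\ge N/G^4$ of them share the index and the value of such a gap. Keep only these, freeze that gap, and replace $G$ by $G^4$.

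The process stops after fewer than $P$ rounds. Since $4^P\le Q^{1/2}$, the final value of $G$ satisfies
\[\exp((\log Q)^3)\le G\le\exp(Q^{1/2}(\log Q)^3)=N^{o(1)}.\]
At least $N/(2G)$ elements of $\Ee$ now have all their unfrozen gaps larger than $G^2$. Fix two of them, $n$ and $n+h$, with $0<h\le4G$.

\medskip\noindent\emph{Step 2: clusters define linear maps.}
Cut $\{1,\dots,P\}$ at the unfrozen gaps into clusters, indexed in increasing order by $c$. Let $\kappa_c$ and $\kappa_c'$ be the least exponents in the $c$th cluster for $n$ and for $n+h$, respectively. Both sequences have gaps larger than $G^2$. With $w_t=B^{h_t}\eta$, the identities \eqref{eqRep} become
\begin{equation}\label{eqClusters}
B^nw_t=\sum_cA^{\kappa_c}v_{tc},\qquad B^{n+h}w_t=\sum_cA^{\kappa'_c}v_{tc},
\end{equation}
with the \emph{same} vectors $v_{tc}\in\ZZ^d$ in both sums. Put $Y=G^{3/2}$, so that $Y=o(G^2)$. Since $\log|v_{tc}|\ll PG$, we have $|v_{tc}|\le e^{o(Y)}$. We claim that
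\begin{equation}\label{eqHidden}
\text{for each $c$ there is a $t$ such that $v_{tc}$ lies in no $V\in\Vv(T,S)$.}
\end{equation}
Choose $t$ with $l_{tj}\ne0$ for some $j$ in the $c$th cluster. Then $A^{\kappa_c}v_{tc}$ is a block of the representation of $B^nw_t$ given by Lemma~\ref{lemmFourier}. Either $a=1$ for this block, or $k_a-k_{a-1}>G^2/L$, in which case $R^{k_a-k_{a-1}}>4Q^4$. So the block is orthogonal to none of the $g_{k_b,i}$, and it lies in no $V\in\Vv(T,S)$. Since $AV=V$, the claim follows.

By \eqref{eqSpan}, the vectors $w_t$ span $W=\QQ[B]\eta$. By Cramer's rule, the linear relations $\sum\beta_tw_t=0$ are spanned by those with integer coefficients of size $e^{O(Q^3)}$. Such a relation gives $\sum_cA^{\kappa_c}\sum_t\beta_tv_{tc}=0$. Lemma~\ref{lemmTop}, applied to the highest nonzero term, shows that $\sum_t\beta_tv_{tc}=0$ for every $c$. Hence there are linear maps $\Phi_c:W\to\QQ^d$ with $\Phi_cw_t=v_{tc}$, and they are nonzero by \eqref{eqHidden}. On $W$, the identities \eqref{eqClusters} give
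\begin{equation}\label{eqMaps}
B^n=\sum_cA^{\kappa_c}\Phi_c,\qquad\sum_cA^{\kappa_c}\Phi_cB^h=\sum_cA^{\kappa_c'}\Phi_c.
\end{equation}

\medskip\noindent\emph{Step 3: the maps intertwine $A$ and $B$.}
We claim that the second identity in \eqref{eqMaps} holds term by term. By Cramer's rule again, there is an integer $\beta\ne0$ such that all the vectors $\beta\Phi_cB^hw_t$ and $\beta\Phi_cw_t$ are integral and of size $e^{o(Y)}$. Evaluate the identity at the vectors $\beta w_t$, and let $c$ be the top index. Both $\Phi_cB^h$ and $\Phi_c$ are nonzero, so Lemma~\ref{lemmTop} forces $|\kappa_c-\kappa'_c|\le CY$.

The difference of the two top terms therefore has the form $A^{\min(\kappa_c,\kappa_c')}u$, with $u$ integral and of size $e^{O(Y)}$. Every other exponent is smaller by at least $G^2-CY$. By Lemma~\ref{lemmTop}, $u=0$ for every $t$. Cancel the top terms and repeat. This proves the claim, that is,
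\[\Phi_cB^h=A^{p_c}\Phi_c,\qquad\text{where }p_c=\kappa_c'-\kappa_c.\]

For $p\in\ZZ$, put $M_p=\sum_{c:\,p_c=p}A^{\kappa_c}\Phi_c$. On $W$ we have $B^n=\sum_pM_p$ and $M_pB^h=A^pM_p$. The second relation implies that $\pi_\theta M_p\varpi_\lambda=0$ on $W\otimes\CC$ unless $\lambda^h=\theta^p$. A pair $(\theta,\lambda)$ satisfies this equation for at most one $p$, and it then has slope $p/h$. Since $\varpi_\lambda$ commutes with $B$, it follows that
\begin{equation}\label{eqMp}
M_p=\sum_{(\theta,\lambda)\text{ of slope }p/h}\pi_\theta\varpi_\lambda B^n\qquad\text{on }W.
\end{equation}

\medskip\noindent\emph{Step 4: the contradiction.}
Let $p$ be any of the numbers $p_c$. Take the largest $c$ with $p_c=p$, and take $t$ as in \eqref{eqHidden}. By Lemma~\ref{lemmTop},
\begin{equation}\label{eqFinal}
M_pw_t\text{ lies in no }V\in\Vv(T,S),\qquad\text{and}\qquad|\pi^+M_pw_t|\ge e^{-CY}.
\end{equation}
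No pair has slope zero, so $p\ne0$ by \eqref{eqMp}. If $p<0$, then the pairs in \eqref{eqMp} with $|\theta|>1$ have $|\lambda|<1$. This gives $|\pi^+M_pw_t|\ll e^{-\gamma n}|w_t|$ for a constant $\gamma>0$. That contradicts \eqref{eqFinal}, because $n\ge\sqrt N$ while $Y$ and $\log|w_t|$ are at most $N^{o(1)}$.

Thus $p>0$. The rational subspace $M_pW$ is $A^p$-invariant, hence $A$-invariant, and it lies in the image of $\Pi_{p/h}$ by \eqref{eqMp}. So $M_pW\subset V_{p/h}$, and \eqref{eqFinal} forces $p/h=b_0$.

Consequently all the $p_c$ are equal to $p=b_0h$. Then $M_p=B^n$ on $W$, and so $B^h=A^p$ on $W$. In particular $W$ is $A$-invariant, and $M_pw_t\in W\subset V_*$. This contradicts \eqref{eqFinal}.
\end{proof}

\section{Proofs of the theorems}\label{secProofs}

We will use the following observation. A dense orbit stays near any given periodic orbit for arbitrarily long stretches of time. Therefore
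\begin{equation}\label{eqGaps}
\parbox{0.85\textwidth}{an orbit is nondense if it avoids a neighborhood of some periodic orbit along an infinite sequence of times with bounded gaps.}
\end{equation}

\subsection{Proofs for toral endomorphisms}

\begin{lemm}\label{lemmDirections}
Let $T$ be ergodic with transpose $A$, and let $r\ge1$. There is a constant $C_1=C_1(T,r)$ such that, for any proper $A$-invariant subspaces $V_1,\dots,V_r$ of $\QQ^d$, there are $\chi\in\ZZ^d$ and $g_i\in E_T^+\cap V_i^\perp$ with $\chi\cdot g_i=1$ and $|\chi|,|g_i|\le C_1$ for all $i$.
\end{lemm}

\begin{proof}
The subspace $V_i^\perp$ is nonzero, rational and $T$-invariant. By Kronecker's theorem it contains a unit vector $u_i\in E_T^+$. Fix $rd$ integer vectors, any $d$ of which are linearly independent. By compactness there is $\gamma>0$ such that, for every unit vector $u$, at most $d-1$ of them satisfy $|\chi\cdot u|<\gamma$. So one of them satisfies $|\chi\cdot u_i|\ge\gamma$ for all $i$. Put $g_i=u_i/(\chi\cdot u_i)$.
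\end{proof}

Given $R\ge10r/\delta$, choose $L$ so large that the norm of $T^{-Lk}$ on $E_T^+$ is at most $R^{-k}/(1+C_1)^2$ for all $k\ge1$. If $(\chi^{(k)},g_i^{(k)})$ is any sequence of data supplied by Lemma~\ref{lemmDirections}, then
\begin{equation}\label{eqTScheme}
\xi_k=A^{Lk}\chi^{(k)},\qquad g_{k,i}=T^{-Lk}g_i^{(k)}
\end{equation}
is an $R$-scheme. The vector $g_{k,i}$ is orthogonal to the $i$th subspace used at step $k$. By Lemma~\ref{lemmDimension}, for $\mu$-almost every $x$ all the points $T^{Lk}x$ are at distance at least $\delta/(4C_1)$ from the origin. So $\mu(ND(T))=1$ by \eqref{eqGaps}.

\begin{proof}[Proof of Theorem~\ref{thmFamily}]
We may replace each map by a nondegenerate power. Indeed, this does not affect the relation $\sim$; we have $Eq(S^a)\subset Eq(S)$ and $D(S^a)\subset D(S)$; and \eqref{eqGaps} applies equally to the original $T$. By Lemma~\ref{lemmDimension}, it suffices to find, with $r$ fixed and $R$ arbitrarily large, a scheme \eqref{eqTScheme} whose measure is concentrated on the required intersection.

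(b) Under either hypothesis, $\bigcup_{S\in\Ss}\Vv(T,S)$ is finite. (For totally irreducible $T$ its only member is $\{0\}$.) Apply Lemma~\ref{lemmDirections} to these subspaces, and use the same data at every step. Proposition~\ref{propKey} gives $\mu(Eq(S))=1$ for each of the countably many $S\in\Ss$.

(a) Take $r=d^2+2$. For each $S\in\Ss$, apply Lemma~\ref{lemmDirections} to the members of $\Vv(T,S)$, repeating some if necessary. List $\Ss$ as $S_1,S_2,\dots$, with every member occurring infinitely often. We choose $0=K_0<K_1<\cdots$ inductively, and use the data of $S_j$ at the steps $K_{j-1}<k\le K_j$.

Suppose that $K=K_{j-1}$ has been chosen. Let $X'$ be the limit obtained by continuing from $X_K$ with the data of $S_j$ forever. The steps after $K$ form an $R$-scheme to which Proposition~\ref{propKey} applies, with $A^{LK}\chi$ in place of $\chi$. Since $\mu_K\le2^Km$, the law of $X'$ is at most $2^K$ times the measure of that scheme. Hence $X'\in Eq(S_j)$ almost surely.

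Choose $N_j$ so that, with probability at least $1-2^{-j}$, the points $S_j^nX'$ with $n\le N_j$ are $1/j$-dense. Then choose $K_j>K$ with $2R^{-K_j}\max_{n\le N_j}\|S_j^n\|\le1/j$. We may couple the final construction with this one so that they agree up to step $K_j$. Then $\dist(X,X')\le2R^{-K_j}$ by \eqref{eqTail}. So the $S_j$-orbit of $X$ is $2/j$-dense with probability at least $1-2^{-j}$. By the Borel--Cantelli lemma, almost surely $X\in D(S)$ for all $S\in\Ss$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
The first assertion is a case of Theorem~\ref{thmFamily}(b). The second follows from the standard fact that $D(T^a)=D(T)$. To see this, let $F$ be the closure of the $T^a$-orbit of a point of $D(T)$. One of the closed sets $T^iF$, $0\le i<a$, has positive measure. It is mapped into itself by the ergodic map $T^a$, so it equals $\TT^d$. Then $F\supset T^{a-i}(T^iF)=\TT^d$.
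\end{proof}

\begin{rema}\label{remInfinite}
Let $T=2I$ on $\TT^2$, and let $\Ss$ consist of all integer matrices with eigenvalues $2$ and $3$. No member of $\Ss$ has a common power with $T$. Every nonzero $\eta\in\ZZ^2$ is an eigenvector, with eigenvalue $2$, of the transpose of some $S\in\Ss$. By Weyl's criterion, $\bigcap_{S\in\Ss}Eq(S)\subset Eq(T)$. So the set in Theorem~\ref{thmFamily}(b) is empty for this family.
\end{rema}

For Theorem~\ref{thmCommuting} we use a bound of Amoroso and Viada \cite[Theorem~6.2]{AV}. If $\Gamma\subset(\CC^*)^J$ is a subgroup of rank $\varrho$ and $\alpha_j\in\CC^*$, then $\alpha_1x_1+\dots+\alpha_Jx_J=1$ has at most $(8J)^{4J^4(J+\varrho+1)}$ solutions in $\Gamma$ with no vanishing subsum.

\begin{proof}[Proof of Theorem~\ref{thmCommuting}]
Let $\Lambda\subset\QQ^d$ be a minimal nonzero subspace invariant under the transposes of all the maps. Fix a nonzero $\chi\in\Lambda\cap\ZZ^d$. The restrictions of the transposes to $\Lambda$ generate a number field $F$, and $\Lambda=F\chi$. Let the transpose $A_i$ of $T_i$ act as $\theta_i\in F$. Then $|A_i^t\chi|\asymp\sigma_i^t$ for $t\geq0$, where $\sigma_i>1$ is the largest modulus of a conjugate of $\theta_i$.

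Let $R_1$ be large. For $k\equiv i\pmod q$, put
\[t_k=\lfloor k\log R_1/\log\sigma_i\rfloor,\qquad\xi_k=A_i^{t_k}\chi,\qquad g_{k,1}=\xi_k/|\xi_k|^2.\]
Then $C^{-1}R_1^k\le|\xi_k|\le CR_1^k$, with $C\geq1$ independent of $R_1$. So this is an $R$-scheme with $r=1$ and $R=R_1/C^2$. By Lemma~\ref{lemmDimension} and \eqref{eqGaps}, we have $\mu(ND(T_i))=1$ for every $i$. As $R$ is arbitrarily large, it remains to verify the hypothesis of Lemma~\ref{lemmCriterion} for each $S\in\Ss$.

Let the transpose $B$ of $S$ act as $\lambda\in F$. By hypothesis, $\lambda$ and $\theta_i$ are multiplicatively independent for every $i$. If $n\in\Nn(\eta)$, then Lemma~\ref{lemmFourier} shows that $B^n\eta\in\Lambda$. So $\eta=\alpha\chi$ with $\alpha\in F^*$, and
\[\sum_{j=1}^J\frac{l_j}{\alpha}x_j=1,\qquad x_j=\theta_{i_j}^{t_{k_j}}\lambda^{-n},\qquad J\le\log Q,\qquad 0<|l_j|\le Q^2.\]
After deleting terms, we may assume that no subsum vanishes. There are $\exp(O((\log Q)^2))$ choices of $J$, $(l_j)$ and $(i_j)$. For each choice, $(x_j)$ lies in a fixed group of rank $2J$, so there are $\exp(O((\log Q)^6))$ solutions. Finally, $x_1$ determines $n$. Hence $\#\Nn(\eta)\le N^{o(1)}$, uniformly in $\eta$.
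\end{proof}

\subsection{Proofs for toral diffeomorphisms}

We use the following standard facts about a $C^2$-Anosov diffeomorphism of $\TT^2$. Its stable foliation is $C^1$ \cite{HP}. Its periodic points are dense, and both foliations are minimal, because it is conjugate to a linear map. Its SRB measure has full support, and Lebesgue-almost every orbit equidistributes for it \cite[Chapter~4]{Bo}.

We also use Marstrand's slicing theorem \cite[Chapter~7]{Fa}: if a planar set meets the vertical lines over a set of dimension one in sets of positive length, then it has dimension two. The following lemma is a variant of Urba\'nski's theorem \cite{Ur} in which sparse visits are prescribed.

\begin{lemm}\label{lemmCantor}
Let $K\ne\TT^2$ be closed with $\wT K=K$. Let $y_j\in K$, and let $n_j$ be positive integers with $n_{j+1}\ge2n_j$. Then
\[E=\{x\in ND(\wT):\dist(\wT^{n_j}x,y_j)\to0\}\]
meets every unstable arc in a set of dimension one.
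\end{lemm}

\begin{proof}
Choose a metric in which $\wT$ expands unstable arcs, and $\wT^{-1}$ expands stable arcs, by factors between $\sigma>1$ and $\sigma'$. Choose a periodic orbit $\mathcal O$ and $r>0$ with $\dist(\mathcal O,K)>3r$. By minimality and the local product structure, there is $\ell>r$ such that every unstable arc of length $\ell$ meets every stable arc of length $2r$. Let $L$ be so large that $2r\sigma^L\ge3\ell$.

Pass to a subarc $I_0$ of the given arc such that $\wT^{t_0}I_0$ has length $2r$ for some $t_0\geq0$. Choose integers $t_0<s_1\le t_1<s_2\le t_2<\cdots$ with $L\le s_k-t_{k-1}\le2L$, in such a way that each $[s_k,t_k]$ is either a point or an interval $[n_j-j,n_j+j]$, and all of the latter with $j$ large occur. Then $\sum_{i\le k}(t_i-s_i)=O((\log t_k)^2)=o(k)$. Let $a_k$ be any point of $K$ in the first case, and let $a_k=\wT^{-j}y_j$ in the second.

We construct nested arcs. An arc of level $k$ has an image of length $2r$ under $\wT^{t_k}$. Given an arc $I$ of level $k-1$, divide it into pieces $I'$ whose images under $\wT^{s_k}$ have lengths in $[3\ell,6\ell]$. The middle third of such an image contains a point $b$ at stable distance at most $r$ from $a_k$. Let $I''\subset I'$ be the arc for which $\wT^{t_k}I''$ has length $2r$ and center $\wT^{t_k-s_k}b$. The arcs $I''$ are the arcs of level $k$. For $x\in I''$ and $s_k\le t\le t_k$,
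\[\dist(\wT^tx,\wT^{t-s_k}a_k)\le r\sigma^{t-t_k}+r\sigma^{s_k-t}\le2r.\]
So every point $x$ of the limit set satisfies $\dist(\wT^{n_j}x,y_j)\le2r\sigma^{-j}$ for large $j$. Its orbit is also at distance more than $r$ from $\mathcal O$ along a sequence of times with bounded gaps. By \eqref{eqGaps}, the limit set lies in $E$.

Define a probability measure $\nu$ on the limit set by $\nu(I'')=\nu(I)|I'|/|I|$. Bounded distortion gives $|I'|/|I''|\le C(\sigma')^{t_k-s_k}$, with $C\geq1$ independent of $L$. Hence $\nu(I)\ll(2C)^k|I|$ for arcs $I$ of level $k$. These arcs are disjoint and have length at most $2r\sigma^{-Lk}$. So any arc $U$ with $\sigma^{-Lk}\le|U|<\sigma^{-L(k-1)}$ has $\nu(U)\ll(2C)^k|U|$. By the mass distribution principle, the limit set has dimension at least $1-\log(2C)/(L\log\sigma)$. Let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmAnosov}]
The stable directions are continuous, so one of (a) and (b) always applies.

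(a) We follow the slicing argument of \cite{LM}. The set $Eq(\wS_k)$ has full Lebesgue measure and is a union of leaves of a $C^1$-foliation. It therefore has full length in every $C^1$ arc transverse to that foliation. In particular, $\bigcap_kEq(\wS_k)$ has full length in every stable arc of $\wT$ contained in $O$.

The set $ND(\wT)$ is a union of stable leaves of $\wT$. By Lemma~\ref{lemmCantor}, with $K$ a fixed point, it meets every unstable arc in dimension one. Apply the slicing theorem in a $C^1$ chart for the stable foliation of $\wT$ inside $O$.

(b) Lift $\phi$ and $\psi$ to $\RR^2$. Their difference is continuous and $\ZZ^2$-periodic, hence bounded. They map a lifted stable leaf to lines parallel to $E_T^-$ and $E_S^-$, respectively, so $E_T^-=E_S^-$. Modulo $E_T^-$, the difference $\phi-\psi$ is constant on each leaf, and so it is constant by minimality. This gives $v$.

By Galois conjugation, also $E_T^+=E_S^+$. The expanding eigenvalues of $T$ and $S$ are units of the same real quadratic field, so $T\sim S$ and $D(T)=D(S)$. This set is invariant under translation by $E_T^-$. Therefore
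\begin{equation}\label{eqTranslate}
x\in D(\wT)\iff\phi(x)\in D(T),\qquad x\in D(\wS)\iff\phi(x)-v\in D(T).
\end{equation}

Let $\Omega=\omega_T(v)$, and suppose first that $\Omega$ is restricted. Then so is $-\Omega$. If $y\in ND(T)$, then $\omega_T(y)\ne\TT^2$, and so $\omega_T(y\pm v)\subset\omega_T(y)\pm\Omega\ne\TT^2$. Thus $ND(T)+v=ND(T)$, and \eqref{eqTranslate} gives $D(\wT)=D(\wS)$.

Otherwise there is a closed set $K=TK\ne\TT^2$ with $K-\Omega=\TT^2$. Take a dense sequence $u_j$ in $\TT^2$, and write $u_j=y_j-z_j$ with $y_j\in K$ and $z_j\in\Omega$. Choose $n_j$ with $n_{j+1}\ge2n_j$ and $T^{n_j}v-z_j\to0$. Let $E$ be the set given by Lemma~\ref{lemmCantor} for $\phi^{-1}K$ and the points $\phi^{-1}y_j$.

For $x\in E$ we have $T^{n_j}(\phi(x)-v)-u_j\to0$. Hence $E\subset ND(\wT)\cap D(\wS)$ by \eqref{eqTranslate}. The set $E$ is a union of stable leaves and meets every unstable arc in dimension one. By the slicing theorem it is thick.
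\end{proof}

\begin{rema}
Both cases of (b) occur for $\wT=T$ and $\wS(x)=T(x-v)+v$. For almost every $v$ we have $\omega_T(v)=\TT^2$, which is not restricted. On the other hand, a closed invariant set $\Omega$ of zero topological entropy is restricted. Indeed, $\Omega+K$ is a factor of $\Omega\times K$, and a proper closed invariant set $K$ has smaller entropy than $\TT^2$.

The conclusion of (a) is necessarily local. If $\wS$ is conjugate to $\wT$ by a diffeomorphism supported in a disc, then $D(\wS)$ and $D(\wT)$ agree outside that disc.
\end{rema}

\end{document}
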